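\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{df}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\AB}{\mathcal A}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\capa}{cap}

\title[Dirichlet spaces over arbitrary domains]
{Pick interpolation in Dirichlet spaces over arbitrary domains and Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $R$ is a planar domain or a Riemann surface, let $\DD(R)$ be the Hilbert space of holomorphic functions on $R$ with finite Dirichlet integral, and $K$ its reproducing kernel. For the unit disk and a suitable choice of the norm, Agler proved that the positivity of the matrix
$$\big[(1-\lambda_i\bar\lambda_j)K(z_i,z_j)\big]$$
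guarantees the existence of a contractive multiplier with values $\lambda_i$ at the points $z_i$. We show that, up to an absolute constant, this theorem and Sarason's commutant lifting theorem are true on every $R$, with no assumption on the boundary, the connectivity or the genus. Moreover the interpolant of least Dirichlet norm is always a solution, so that the problem is solved by a linear operator. We also characterize, on every $R$, the Carleson measures and the interpolating sequences, thus extending the theorems of Stegenga and of Bishop and Marshall--Sundberg.
\end{abstract}

\maketitle

\section{Introduction}
If $R$ is a planar domain, or more generally a connected Riemann surface, the analytic Dirichlet space $\DD=\DD(R)$ consists of the holomorphic functions $f$ on $R$ for which
$$\|f\|^2:=|f(o)|^2+\frac1\pi\iint_R|f'(z)|^2dxdy<\infty,$$
where $o\in R$ is a base point. It is a Hilbert space with a reproducing kernel $K$. Its multipliers, the functions $\varphi$ such that $\varphi\DD\subset\DD$, form a Banach algebra $\MM$ for the operator norm $\|\cdot\|_\MM$. General references are the survey \cite{arc} and the books \cite{AM,EKMR}.

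When $R$ is the unit disk $\mathbb D$, the function theory of $\DD$ rests on three theorems. Stegenga \cite{ste} described the Carleson measures, and with them the multipliers, by means of capacity. Agler showed that Pick's interpolation theorem holds for the multipliers, after an equivalent renorming (see \cite{AM}); the same is true \cite{BTV} of its generalization by Sarason \cite{sar}. Finally Bishop \cite{bis} and Marshall--Sundberg \cite{MS} characterized the interpolating sequences. All the proofs use an explicit formula for the kernel or analysis on the unit circle.

Problem 38 of \cite{arc} calls for a theory of Dirichlet spaces on planar domains. Wei and Zinsmeister \cite{WZ} took it up for rectifiable Jordan curves, and found that the interior energy, the exterior energy and the Douglas integral of boundary functions are comparable exactly on chord-arc curves. The three theorems above are conformally invariant, so for them the difficulty lies in the topology of the domain. Finitely connected domains were studied by Chan \cite{cha}, and spaces on bordered surfaces embedded in a ball by Arcozzi, Rochberg and Sawyer \cite{ARS}, with methods that depend on the finiteness of the surface. In full generality, the results we know of concern bounded functions. Sakai \cite{sa1} proved that $\DD(R)$ contains a non-constant bounded function as soon as it contains a non-constant one (see also \cite{har}), and Richter and Shields \cite{RSh} proved that on a planar domain each element of $\DD$ is a quotient of two bounded ones.

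The main result of this paper is that Pick's theorem holds on every $R$ up to an absolute constant $C$. Namely, if $z_1,\dots,z_m\in R$ and $\lambda_1,\dots,\lambda_m\in\mathbb C$ satisfy
\begin{equation}\label{pick}
\big[(1-\lambda_i\bar\lambda_j)K(z_i,z_j)\big]_{i,j}\ge0,
\end{equation}
which is the usual necessary condition for interpolation by a multiplier of norm at most $1$, then the function $f\in\DD$ of least norm with $f(z_i)=\lambda_i$ is a multiplier and
$$\|f\|_\MM\le C.$$
We prove this in Sarason's form, for an arbitrary invariant subspace (Theorem \ref{main}). Notice that $f$ depends linearly on the data. We have not found this feature in the literature even for the disk, and it fails for the Hardy space. We also obtain the other two theorems on every $R$, with constants independent of $R$ (Theorems \ref{carl} and \ref{interp}), and we show that every element of $\DD(R)$ is a quotient of two multipliers.

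Since there is no boundary to work on and no formula for $K$, a different tool is needed. It will be the following property: for each $f\in\DD$ there is an $f^*\in\DD$, of no larger norm, such that
$$\sup_R|f^*-\bar f|\le\sqrt\pi\,\|f\|.$$
Thus $ff^*$ is a holomorphic substitute for $|f|^2$, and the test functions of real potential theory become available inside $\DD$.

Here is the plan of the paper. In Sect.~2 we fix the notation and locate the values of the kernel. In Sect.~3 we construct $f^*$ and derive a truncation procedure and an energy inequality. Sect.~4 deals with invariant subspaces, and Sect.~5 contains the proof of the main theorem. Carleson measures and interpolating sequences are treated in Sect.~6.

\section{Dirichlet spaces over a Riemann surface}
It costs nothing, and it is needed in one proof, to allow a weight. So we fix a connected Riemann surface $R$, a point $o\in R$ and an arbitrary measurable function $\omega:R\to[1,\infty)$; the case of the introduction is $\omega=1$. We put $dA=\omega\,dxdy/\pi$ in local coordinates and
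$$D(f,g)=\int f'\,\overline{g'}\,dA,\qquad D(f)=D(f,f),\qquad \langle f,g\rangle=f(o)\overline{g(o)}+D(f,g).$$
All integrals against $dA$ will be quadratic in derivatives, hence independent of the coordinates. The space $\DD$ of holomorphic $f$ with $D(f)<\infty$ is a Hilbert space in which evaluations are locally uniformly bounded, because $\omega\ge1$. A bounded sequence in $\DD$ that converges pointwise converges weakly. We write $K_w=K(\cdot,w)$ for the reproducing kernel. Then $K_o=1$, and $k=K-1$ is the reproducing kernel of $\DD_o=\{f\in\DD:f(o)=0\}$. The bounded elements of $\DD$ form an algebra, denoted by $\AB$. The symbol $\lesssim$ stands for an inequality with an absolute constant.

We give $\DD^d$ its Hilbert norm, and we write $(a|b)$ and $|a|$ for the scalar product and the norm of $\mathbb C^d$. For a holomorphic $\varphi:R\to\mathbb C^d$ we set
$$\|\varphi\|_\MM=\sup_{g\in\DD,\ \|g\|\le1}\|g\varphi\|,\qquad [\varphi]^2=\sup_{g\in\DD,\ \|g\|\le1}\int|g|^2|\varphi'|^2dA.$$
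The kernels are eigenvectors of the adjoint of each multiplication operator $M_\varphi$, $\varphi\in\MM$. This and the product rule give
\begin{equation}\label{mult}
\|\varphi\|_\infty\le\|\varphi\|_\MM,\qquad[\varphi]\le2\|\varphi\|_\MM,\qquad\|\varphi\|_\MM\le\|\varphi\|_\infty+[\varphi].
\end{equation}
A positive Borel measure $\mu$ on $R$ is a \emph{Carleson measure} if $\int|g|^2d\mu\le c\|g\|^2$ for some $c$ and all $g\in\DD$.

For $L>0$ let $r=(1-e^{-L})^{1/2}$ and
$$\kappa(\zeta)=\log\frac1{1-r\zeta},\qquad\Omega_L=\kappa(\mathbb D).$$
The function $\kappa$ is the kernel $k_r$ of the unweighted disk with base point $0$. It is univalent near $\overline{\mathbb D}$ and maps $[0,r]$ onto $[0,L]$. Since $-\log(1-r)=L+\log(1+r)$ and $r\le\sqrt L$, the domain $\Omega_L$ lies in the disk $\{|\zeta|\le L+\sqrt L\}$. It also lies in the half-strip
$$\Sigma=\{\zeta:\ \re\zeta\ge-\log2,\ |\im\zeta|\le\pi/2\}.$$
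The purpose of this section is to show that the disk is extremal among all surfaces.

\begin{theo}\label{range}
If $w\in R$ and $L=k(w,w)>0$, then $k_w(R)\subset\Omega_L$. In particular $k(z,w)\in\Sigma$ for all $z,w\in R$.
\end{theo}

Following an idea of Sakai \cite{sa1}, we first transfer the problem to the plane.

\begin{df}
Let $L>0$. A quadrature pair of length $L$ consists of a domain $W\subset\mathbb C$ containing $0$ and $L$, and an integrable function $\nu$ with $\nu\ge1$ on $W$ and $\nu=0$ elsewhere, such that
\begin{equation}\label{quad}
\frac1\pi\iint_W\psi'\,\nu\,dxdy=\psi(L)-\psi(0)
\end{equation}
for every holomorphic $\psi$ on $W$ with $\iint_W|\psi'|^2\nu\,dxdy<\infty$.
\end{df}
\noindent The choice $\psi(z)=z$ gives $\iint\nu\,dxdy=\pi L$. For a non-constant $u\in\DD$ put $\nu_u(\zeta)=\sum_{u(x)=\zeta}\omega(x)$. This function is at least $1$ on $u(R)$, and by a change of variables
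\begin{equation}\label{push}
D(\psi\circ u)=\frac1\pi\iint|\psi'|^2\nu_u\,dxdy,\qquad D(\psi\circ u,u)=\frac1\pi\iint\psi'\,\nu_u\,dxdy,
\end{equation}
the second formula being valid when the first integral is finite. If $u=k_w$, then $u(o)=0$, $u(w)=L$ and $D(F,u)=F(w)-F(o)$ for $F\in\DD$. So $(u(R),\nu_u)$ is a quadrature pair of length $L$. In particular $(\Omega_L,\chi_{\Omega_L})$ is one, and Theorem \ref{range} is a consequence of the following

\begin{prop}\label{pair}
If $(W,\nu)$ is a quadrature pair of length $L$, then $W\subset\Omega_L$.
\end{prop}

Before the proof we recall three classical facts.
\begin{itemize}
\item[(F1)] Let $h$ be bounded with compact support. Its Cauchy transform $\mathcal Ch=\frac1{\pi z}*h$ is continuous, and $\bar\partial\mathcal Ch=h$. The Beurling transform $\mathcal Bh=\partial\mathcal Ch$ is bounded on $L^p$ for $1<p<\infty$, and $\iint h_1\mathcal Bh_2=\iint h_2\mathcal Bh_1$. The potential $Z=\frac1{2\pi}\log|z|*h$ belongs to $C^1\cap W^{2,2}_{loc}$, with $\Delta Z=h$ and $4\partial^2Z=\mathcal Bh$. See \cite[Chapter 4]{AIM}.
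\item[(F2)] (Aleksandrov's maximum principle, \cite[Theorem 9.1]{GT}.) Let $G\subset\mathbb C$ be a bounded domain and $Z\in C(\overline G)\cap W^{2,2}_{loc}(G)$. If $\sum a_{ij}\partial_i\partial_jZ\ge0$ a.e.\ for a bounded, measurable, uniformly elliptic matrix $(a_{ij})$, then $Z\le\max_{\partial G}Z$.
\item[(F3)] Let $G$ be a bounded domain whose boundary consists of finitely many disjoint analytic Jordan curves. Let $B_G(z,w)$ be the reproducing kernel of the space of derivatives of holomorphic functions in $L^2(G,dxdy/\pi)$. When $w$ stays in a compact subset of $G$, the functions $B_G(\cdot,w)$ extend holomorphically, with a uniform bound, to a fixed neighborhood of $\overline G$. This follows by reflection from the expression of $B_G$ through the Green function and the harmonic measures; see \cite{ber}.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{pair}]
Write $\Omega=\Omega_L$ and $T(z)=\frac1z-\frac1{z-L}$. We first assume that $W$ and $\nu$ are bounded.

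Let $h$ be bounded, compactly supported and zero on $W$. Then $\psi=\mathcal Ch$ is admissible in \eqref{quad}, which reads $\iint\nu\,\mathcal Bh=\iint hT$. By the symmetry of $\mathcal B$,
\begin{equation}\label{Bnu}
\mathcal B\nu=T\quad\text{a.e. on }\mathbb C\setminus W.
\end{equation}
Next define a meromorphic function $S$ near $\overline\Omega$ by
$$S(\kappa(\zeta))=-\frac{1-r\zeta}{\zeta(\zeta-r)}.$$
The right-hand side is the reciprocal of a Blaschke product, so $|S|>1$ in $\Omega$. For $z=\kappa(\zeta)$ we have $S\,dz=(\frac1\zeta-\frac1{\zeta-r})d\zeta$. Hence $T-S$ is holomorphic near $\overline\Omega$, and $d\bar z=S\,dz$ along $\partial\Omega$, where $\bar z=-\log(1-r/\zeta)$. By \eqref{quad} for the pair $(\Omega,\chi_\Omega)$, outside $\overline\Omega$ the function $\mathcal C\chi_\Omega$ equals $\int_0^L\frac{dx}{z-x}$, whose derivative is $T$. The function $\mathcal C\chi_\Omega-\bar z$ is holomorphic in $\Omega$ and continuous on $\overline\Omega$, and its differential along $\partial\Omega$ is $(T-S)dz$. It is therefore a primitive of $T-S$, so that
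\begin{equation}\label{Bchi}
\mathcal B\chi_\Omega=T-S\quad\text{in }\Omega.
\end{equation}

Let $Z$ be the potential of $\nu-\chi_\Omega$, as in (F1). On $\Omega\cap W$ we have $\Delta Z\ge0$, and there we let $(a_{ij})$ be the identity matrix. At almost every point of $\Omega\setminus W$ we have $\Delta Z=-1$ and, by \eqref{Bnu} and \eqref{Bchi}, $4\partial^2Z=S$. So the Hessian of $Z$ has the eigenvalues $(|S|-1)/2$ and $-(|S|+1)/2$. At such a point we let $(a_{ij})$ have the same eigenvectors, with the respective eigenvalues $1$ and $(|S|-1)/(|S|+1)$. Then $\sum a_{ij}\partial_i\partial_jZ\ge0$ a.e.\ in $\Omega$, and $(a_{ij})$ is uniformly elliptic on compact subsets. Applying (F2) to an exhaustion of $\Omega$ we get $Z\le\max_{\partial\Omega}Z$ in $\Omega$.

Since $\nu-\chi_\Omega$ has compact support and integral zero, $Z$ is harmonic at infinity, and it is subharmonic in $\bar{\mathbb C}\setminus\overline\Omega$. Thus its maximum over the whole sphere is attained at a point of $\partial\Omega$. As $Z$ is $C^1$, its gradient vanishes at that point. By Hopf's boundary lemma $Z$ is constant outside $\overline\Omega$. Hence $\nu=0$ a.e.\ there, and the open set $W$ lies in $\overline\Omega$, and so in $\Omega$.

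We now treat the general case. Exhaust $W$ by domains $W_0\Subset W_1\Subset\cdots$ as in (F3), with $0,L\in W_0$. For $j\ge1$ let $\nu_j=\min(\nu,j)$ on $W_{j-1}$ and $\nu_j=1$ on $W_j\setminus W_{j-1}$. Let $u_j$ be the kernel $k(\cdot,L)$ of the surface $W_j$ with weight $\nu_j$ and base point $0$, and put
$$L_j=u_j(L)=\frac1\pi\iint_{W_j}|u_j'|^2\nu_j\,dxdy.$$
This is the squared norm of the evaluation at $L$. The norms increase with $j$, so $L_j$ decreases to a limit $L_\infty$. Testing on the function $z$, whose squared norm is at most $L$, gives $L_\infty\ge L$.

If $\gamma$ is a path from $0$ to $L$ in $W_0$, the reproducing property of $u_j$, applied to a primitive of $B_{W_j}(\cdot,z)$, gives
$$u_j'(z)=\int_\gamma B_{W_j}(z,w)\,d\bar w-\frac1\pi\iint_{W_{j-1}}B_{W_j}(z,\cdot)\,u_j'\,(\nu_j-1)\,dxdy.$$
By (F3), $u_j$ is holomorphic near $\overline{W_j}$. So it is bounded and has bounded valence, and the quadrature pair that it defines is of the kind already treated. Therefore $u_j(W_j)\subset\Omega_{L_j}$.

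A subsequence of $(u_j)$ converges locally uniformly in $W$ to a function $v$ with $v(0)=0$ and $v(L)=L_\infty$, and $\frac1\pi\iint|v'|^2\nu\le L_\infty$ by Fatou's lemma. Using \eqref{quad} with $\psi=v$ we find
$$\frac1\pi\iint_W|v'-1|^2\nu\,dxdy\le L_\infty-2L_\infty+L\le0.$$
So $v(z)=z$ and $L_\infty=L$. Consequently $W\subset\overline\Omega$, and again $W\subset\Omega$.
\end{proof}

Sakai \cite{sa1} used the valence function in this way to bound the kernel that reproduces the derivative at a point. Theorem \ref{range} is a two-point form of his estimate and belongs to his theory of quadrature domains \cite{sa2}. We make no claim of priority for it. We have given a proof because we need Proposition \ref{pair} for arbitrary $\nu$.

\section{Conjugation and truncation}
In this section we show that $\DD$ is stable under complex conjugation up to a bounded error, and we draw the two consequences on which the rest of the paper depends.

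\begin{theo}\label{conj}
For every $f\in\DD$ there exists $f^*\in\DD$ such that
$$f^*(o)=\overline{f(o)},\qquad D(f^*)\le D(f),\qquad\sup_R|f^*-\bar f|^2\le\pi D(f).$$
\end{theo}

\begin{proof}
We may assume that $f(o)=0$. Let $c$ be a finitely supported function on $R$. By Theorem \ref{range},
$$\Big\|\sum_z\overline{c(z)}k_z\Big\|^2-\Big\|\sum_zc(z)k_z\Big\|^2=\sum_{z,w}c(z)\overline{c(w)}\,2i\im k(z,w)\le\pi\|c\|_{\ell^1}^2.$$
Therefore
$$\Big|\sum_zc(z)f(z)\Big|=\Big|\Big\langle f,\sum_z\overline{c(z)}k_z\Big\rangle\Big|\le\|f\|\Big(\Big\|\sum_zc(z)k_z\Big\|+\sqrt\pi\,\|c\|_{\ell^1}\Big).$$
The Hahn--Banach theorem in $\DD_o\oplus\ell^1(R)$ provides $f^*\in\DD_o$ and a function $e$ on $R$, with $\|f^*\|\le\|f\|$ and $|e|\le\sqrt\pi\|f\|$, such that
$$\sum_zc(z)f(z)=\Big\langle\sum_zc(z)k_z,f^*\Big\rangle+\sum_zc(z)e(z)$$
for all $c$. This means that $f=\overline{f^*}+e$.
\end{proof}

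Without the bound on $D(f^*)$, a statement of this kind follows from Alexander's area inequality \cite{ale}. Obtaining an energy bound and a uniform bound at once by duality is in the spirit of Bourgain and Brezis \cite{BB}.

The function $f^*$ is not unique, and any choice will do. If $f\in\AB$ then $f^*\in\AB$. For $g\in\DD^d$ we define $g^*$ coordinatewise, so that
\begin{equation}\label{star}
\|g\|\le1\quad\Longrightarrow\quad\|g^*\|\le1\ \text{ and }\ |g^*-\bar g|\le2.
\end{equation}

\begin{lem}\label{trunc}
Let $g\in\DD^d$ with $\|g\|\le1$, and let $t\ge2$. Put $s=(t^2+|g|^2)^{1/2}$ and $\tau=|g'|+|(g^*)'|$. Then $\theta_t=t\,(t^2+\sum_ig_ig_i^*)^{-1/2}$ is holomorphic on $R$, and
\begin{equation}\label{theta}
\frac t{\sqrt2\,s}\le|\theta_t|\le\frac{\sqrt2\,t}s,\qquad|\theta_t'|\lesssim\frac{t(|g|+2)}{s^3}\,\tau.
\end{equation}
Moreover $\theta_t$ and $\theta_tg_i$ belong to $\AB$, $\|\theta_tg_ig_j\|\lesssim t$, and $\theta_tg\to g$ in $\DD^d$ as $t\to\infty$.
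\end{lem}

\begin{proof}
Let $p=\sum g_ig_i^*$. By \eqref{star}, $|p-|g|^2|\le2|g|\le|g|^2/2+2\le s^2/2$ and $|p'|\le(|g|+2)\tau$. Hence $\re(t^2+p)\ge s^2/2$ and $|t^2+p|\le2s^2$. So the principal square root is defined and \eqref{theta} holds. Since $|g|+2\le2s$, it follows that $\theta_t$ and $\theta_tg$ are bounded and that
$$|\theta_t'|\lesssim\tau/t,\qquad|(\theta_tg)'|\lesssim\tau,\qquad|(\theta_tg_ig_j)'|\lesssim t\tau.$$
Now $\int\tau^2dA\le4$, while $\theta_t\to1$ and $\theta_t'\to0$ pointwise. The remaining assertions follow, the last one by dominated convergence.
\end{proof}

In particular $\AB$ is dense in $\DD$. The second consequence is a holomorphic version of Caccioppoli's inequality, in which $gg^*$ replaces the square of the cut-off function. We shall use the fact that if $u$ takes its values in $\Sigma$, then $V=u+4$ satisfies $|\arg V|\le\pi/6$, and
\begin{equation}\label{sector}
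|V|\ge\max(3,|u|),\qquad\re\frac1V\ge\frac1{2|V|},\qquad\re\frac1{V^2}\ge\frac1{2|V|^2}.
\end{equation}

\begin{lem}\label{cacc}
Let $g\in\AB$ with $\|g\|\le1$.
\begin{itemize}
\item[{\rm(a)}] If $u\in\AB^d$ and $\max(\|u\|_\infty,\|u\|)\le B$, then
$$\int|g|^2|u'|^2dA\le4\re D(gg^*u,u)+72B^2.$$
\item[{\rm(b)}] If $u\in\DD$ takes its values in $\Sigma$, $V=u+4$ and $\int|u'/V|^2dA\le1$, then
$$\int|g|^2|u'/V|^2dA\le-4\re D(gg^*/V,u)+72.$$
\end{itemize}
\end{lem}

\begin{proof}
In case (a) put $w=u$ and $\rho=|u'|$. In case (b) put $w=-1/V$, $\rho=|u'/V|$ and $B=1$. In both cases
$$\re(w'|u')\ge\rho^2/2,\qquad|w'||u'|=\rho^2,\qquad|w||u'|\le B\rho,\qquad\int\rho^2dA\le B^2.$$
Let $Y^2=\int|g|^2\rho^2dA$, which is finite. We have
$$D(gg^*w,u)=\int|g|^2(w'|u')\,dA+\int g(g^*-\bar g)(w'|u')\,dA+\int(gg^*)'(w|u')\,dA.$$
The first term has real part at least $Y^2/2$. By \eqref{star} and the Cauchy--Schwarz inequality, the second has modulus at most $2BY$. Since $|(gg^*)'|\le|g'|(|g|+2)+|g||(g^*)'|$, the third has modulus at most $B(2Y+2B)$. Thus
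$$\re D(gg^*w,u)\ge Y^2/2-4BY-2B^2\ge Y^2/4-18B^2,$$
which is the assertion.
\end{proof}

\section{Invariant subspaces}
A closed subspace $N$ of $\DD$, or of $\DD^d$, is called \emph{invariant} if $\varphi N\subset N$ for all $\varphi\in\MM$. At this stage we do not even know that there are non-constant multipliers. We will show that there are plenty of them in each invariant subspace.

\begin{theo}\label{inv}
Let $N\subset\DD$ be invariant, and let $P_N$ be the orthogonal projection onto $N$. The following statements hold.
\begin{itemize}
\item[{\rm(1)}] $N\cap\MM$ is dense in $N$; in particular $\MM$ is dense in $\DD$. Every element of $\DD$ is the quotient of a multiplier by a multiplier without zeros.
\item[{\rm(2)}] Let $z\in R$, $u=P_NK_z$ and $L=u(z)=\|u\|^2$. If $L>0$ then $u(R)\subset\Omega_L$. Moreover $u\in\MM$ and $\|u\|_\MM\lesssim\|u\|\,\|K_z\|$.
\end{itemize}
\end{theo}

The multipliers will be built from potentials.

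\begin{lem}\label{pot}
For every $h\in\AB$ there are multipliers $b_t$, $t\ge1$, without zeros, such that $\|b_t\|_\MM\lesssim1$, $b_th\in\MM$, and $b_t\to1$ pointwise as $t\to\infty$.
\end{lem}

\begin{proof}
For a probability measure $\mu$ on $R$ put $u(z)=\int k(z,w)\,d\mu(w)$ and $V=u+4$. Theorem \ref{range} gives $|k(z,w)|=|k_z(w)|\le k(z,z)+k(z,z)^{1/2}$, so $u$ is holomorphic. Its values lie in the closed convex set $\Sigma$. We claim that
\begin{equation}\label{hardy}
\int|g|^2\Big|\frac{V'}V\Big|^2dA+\int\frac{|g|^2}{|V|}\,d\mu\le80\|g\|^2,\qquad g\in\DD.
\end{equation}
The potentials of the normalized restrictions of $\mu$ to a compact exhaustion converge locally uniformly to $u$. So by Fatou's lemma we may assume that $\mu$ has compact support, and also that $g\in\AB$ and $\|g\|=1$. Then $u\in\DD_o$ and $D(F,u)=\int Fd\mu-F(o)$ for $F\in\DD$. The choice $F=-1/V$ gives
$$\int\frac{|u'|^2}{V^2}\,dA=\frac14-\int\frac{d\mu}V,$$
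whence $\int|u'/V|^2dA\le1/2$ by \eqref{sector}. Lemma \ref{cacc}(b) now shows that
$$\int|g|^2|u'/V|^2dA+4\re\int\frac{gg^*}V\,d\mu\le|g(o)|^2+72.$$
Since $4\re(gg^*/V)\ge(2|g|^2-8|g|)/|V|\ge(|g|^2-16)/|V|$, we obtain \eqref{hardy}.

If $h$ is constant take $b_t=1$. Otherwise take $d\mu=|h'|^2dA/D(h)$ and $b_t=t/(t+V)$. As $\re V>0$, we have $|b_t|\le\min(1,t/|V|)$ and $|b_t'|\le|V'/V|$, and hence
$$|(b_th)'|\le\|h\|_\infty|V'/V|+t|h'|/|V|.$$
The lemma follows from \eqref{hardy} and \eqref{mult}.
\end{proof}

\begin{lem}\label{ideal}
Let $G\subset\DD^d$ be invariant. If $n\in G$, $h\in\AB$ and $hn\in\DD^d$, then $hn\in G$.
\end{lem}

\begin{proof}
The functions $(b_th)n=b_t(hn)$ belong to $G$, are bounded in $\DD^d$ and tend to $hn$ pointwise, hence weakly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Let $n\in N$ with $\|n\|\le1$, and let $\theta_t$ be associated with $n$ by Lemma \ref{trunc}. By Lemma \ref{ideal} we have $\theta_tn\in N\cap\AB$, and $\theta_tn\to n$. Each $h\in N\cap\AB$ is the weak limit of the functions $b_th\in N\cap\MM$. So the subspace $N\cap\MM$ is dense in $N$. Next let $f\in\DD$ with $\|f\|\le1$, and let $\theta=\theta_2$ be associated with $f$. Lemma \ref{pot}, applied to $\theta$ and to $\theta f$, gives two multipliers without zeros whose product $b$ satisfies $b\theta,\,b\theta f\in\MM$. Since $f=b\theta f/(b\theta)$, part (1) is proved.

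We turn to (2). If $u$ is constant then $u=L=L^2$ and the assertions are clear. So let $u$ be non-constant and put $a=u(o)$. Define
$$W=u(R)\cup a\Omega_1,\qquad\nu=\nu_u+\chi_{a\Omega_1},$$
the set $a\Omega_1$ being omitted if $a=0$. Since $\Omega_1$ contains $0$ and $1$, the set $W$ is a domain containing $0$ and $L$. We will check that $(W,\nu)$ is a quadrature pair of length $L$.

Let $\psi$ be holomorphic in $W$ with $\iint|\psi'|^2\nu<\infty$ and $\psi(0)=0$. By \eqref{push}, $F=\psi\circ u$ belongs to $\DD$, and we may assume that $\|F\|\le1$. Let $\theta_t$ be associated with $F$, let $\psi_1(\zeta)=\psi(\zeta)/\zeta$, and put $h=\theta_t\cdot\psi_1\circ u$. Choose a closed disk $\{|\zeta|\le\delta\}$ in $W$. The functions $\psi_1$ and $\psi_1'$ are bounded on this disk, and on the set $\{|u|>\delta\}$ we have $h=(\theta_tF)/u$ with $\theta_tF\in\AB$. So on each of the sets $\{|u|\le\delta\}$ and $\{|u|>\delta\}$ the function $h$ is bounded and has finite energy; that is, $h\in\AB$. By Lemma \ref{ideal}, $\theta_tF=hu\in N$, and letting $t\to\infty$ we get $F\in N$. Therefore
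$$\psi(L)=F(z)=\langle F,u\rangle=\bar a\,\psi(a)+\frac1\pi\iint\psi'\nu_u\,dxdy.$$
By \eqref{quad} for $\Omega_1$, we have $\bar a\,\psi(a)=\frac1\pi\iint_{a\Omega_1}\psi'\,dxdy$. This proves \eqref{quad} for $(W,\nu)$, and Proposition \ref{pair} gives $u(R)\subset\Omega_L$.

Since $K(z,z)\ge\max(1,L)$, both $\|u\|_\infty$ and $\|u\|$ are at most $B=2(LK(z,z))^{1/2}$. If $g\in\AB$ and $\|g\|\le1$, then $gg^*u\in N$ by Lemma \ref{ideal}, so that
$$\re D(gg^*u,u)=L\re\big(g(z)g^*(z)\big)-|g(o)u(o)|^2\le LK(z,z).$$
Lemma \ref{cacc}(a) and the density of $\AB$ give $[u]\lesssim B$, and we conclude by \eqref{mult}.
\end{proof}

Let us compare Theorem \ref{inv} with earlier work.
\begin{enumerate}
\item[(i)] Part (1) replaces the bounded functions of \cite{sa1,RSh} by multipliers. It shows that $\DD$ and $\MM$ have the same zero sets. For the disk, and for all complete Pick spaces, the quotient representation is in \cite{AHMR1}.
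\item[(ii)] For $z=o$, part (2) says that the extremal function $P_N1/\|P_N1\|$, when it is defined, is a multiplier of norm $\lesssim1$. That extremal functions in the disk are multipliers is a theorem of Richter and Sundberg \cite{RSu}.
\end{enumerate}

\section{The theorems of Pick and Sarason}
Throughout this section $N\subset\DD$ is an invariant subspace and $Q=I-P_N$. We denote by $\mathcal X$ the algebra of bounded operators on $N^\perp$ that commute with all the compressions $QM_\varphi|_{N^\perp}$, $\varphi\in\MM$. Since $Q(\varphi Qg)=Q(\varphi g)$, each $X\in\mathcal X$ satisfies
\begin{equation}\label{comm}
XQ(\varphi g)=Q(\varphi\,XQg),\qquad\varphi\in\MM,\ g\in\DD.
\end{equation}
We can now state the main result of the paper.

\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. For every $X\in\mathcal X$ the function $f=XQ1$ is a multiplier, $X=QM_f|_{N^\perp}$, and
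$$\|X\|\le\|f\|_\MM\le C\|X\|.$$
More generally, if $X_1,\dots,X_d\in\mathcal X$ and $\sum_j\|X_jg\|^2\le\|g\|^2$ for all $g\in N^\perp$, then $f=(X_jQ1)_{j=1}^d$ satisfies $\|f\|_\MM\le C$.
\end{theo}

It helps to think of $N$ as the functions that vanish on a set, and of $N^\perp$ as the functions that are harmonic off that set. The proof starts with a substitute for harmonic measure.

\begin{lem}\label{harm}
For every $z\in R$ there is a Carleson measure $\sigma$ with $\sigma(R)\le1$ such that
\begin{align}
\int|n|^2d\sigma&\le78\,\|n\|^2&&\text{for all }n\in N,\label{h1}\\
|f(z)|&\le4\int|f|\,d\sigma+8\|f\|&&\text{for all }f\in N^\perp.\label{h2}
\end{align}
\end{lem}

\begin{proof}
Let $u=P_NK_z$, $L=u(z)$ and $V=u+4$. By Theorem \ref{inv}(2), $u$ is a multiplier with values in $\Sigma$. So $1/V\in\MM$ by \eqref{mult}, and
$$d\sigma=\frac{\delta_z}{L+4}+\Big|\frac{u'}V\Big|^2dA$$
is a Carleson measure, with a constant that may depend on $z$. We have $u\MM\subset N$, and $\MM$ is dense, so $u\DD\subset N$. Hence
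\begin{equation}\label{rep}
\langle Fu/V,u\rangle=\frac L{L+4}F(z),\qquad F\in\DD.
\end{equation}
For $F=1$ this reads
$$\frac{|u(o)|^2}{V(o)}+4\int\frac{|u'|^2}{V^2}\,dA=\frac L{L+4}.$$
Taking real parts and using \eqref{sector} we get $\int|u'/V|^2dA\le1/2$, and so $\sigma(R)\le1$.

Let $f\in N^\perp$. Then $\langle f,u\rangle=0$ and $fu/V=f-4f/V$. So \eqref{rep} with $F=f$ gives
\begin{align*}
\frac{f(z)}4&=\frac{f(z)}{L+4}-\langle f/V,u\rangle\\
&=\frac{f(z)}{L+4}+\int f\,\frac{|u'|^2}{V^2}\,dA-\frac{f(o)\overline{u(o)}}{V(o)}-\int\frac{f'\,\overline{u'}}V\,dA.
\end{align*}
Each of the last two terms has modulus at most $\|f\|$, which proves \eqref{h2}.

It is enough to prove \eqref{h1} for $n\in N\cap\AB$ with $\|n\|=1$. By Lemma \ref{ideal} we have $nn^*/V\in N$, so
$$-D(nn^*/V,u)=\frac{|n(o)|^2\,\overline{u(o)}}{V(o)}-\frac{n(z)n^*(z)}{L+4}.$$
The real part of this number is at most $5/4$, because $\re(nn^*)\ge|n|^2-2|n|\ge-1$. Lemma \ref{cacc}(b) gives $\int|n|^2|u'/V|^2dA\le77$. Finally $|n(z)|^2=|\langle n,u\rangle|^2\le L$.
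\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We proceed in two steps. The first one is the maximum principle
\begin{equation}\label{max}
\|XQ1\|_\infty\lesssim\|X\|,\qquad X\in\mathcal X.
\end{equation}
Fix $z\in R$, take $\sigma$ from Lemma \ref{harm}, and put
$$J=\sup\big\{\|XQ1\|_{L^2(\sigma)}:\ X\in\mathcal X,\ \|X\|\le1\big\}.$$
This number is finite because $\sigma$ is a Carleson measure. We will bound it by comparing $X$ with $X^2$.

Let $\|X\|\le1$, $f=XQ1$ and $f_2=X^2Q1=Xf$. Both functions have norm at most $1$ in $\DD$ and at most $J$ in $L^2(\sigma)$. By \eqref{comm},
$$G=\{(g,h)\in\DD^2:\ XQg=Qh\}$$
is an invariant subspace of $\DD^2$. It contains $(1,f)$ and $(f,f_2)$. Let $\theta=\theta_2$ be associated with $(f,f_2)/\sqrt2$ by Lemma \ref{trunc}. Then $\theta,\theta f\in\AB$, the functions $\theta f^2$ and $\theta f_2$ have norm $\lesssim1$, and $1/|\theta|\lesssim1+|f|+|f_2|$. Multiplying $(1,f)$ by $\theta f$ and $(f,f_2)$ by $\theta$, we see from Lemma \ref{ideal} that $(\theta f,\theta f^2)$ and $(\theta f,\theta f_2)$ belong to $G$. Subtracting, we obtain
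$$n:=\theta\,(f^2-f_2)\in N,\qquad\|n\|\lesssim1.$$
So $\|n\|_{L^2(\sigma)}\lesssim1$ by \eqref{h1}. On the other hand
$$|f|^2\le|f_2|+|n/\theta|\lesssim|f_2|+|n|\,(1+|f|+|f_2|).$$
We integrate against $\sigma$, use the Cauchy--Schwarz inequality and take the supremum over $X$. This gives $J^2\lesssim1+J$, hence $J\lesssim1$, and \eqref{max} follows from \eqref{h2}.

In the second step we let $X_1,\dots,X_d$ and $f$ be as in the last assertion of the theorem. Clearly $\|f\|\le1$. For each unit vector $\xi\in\mathbb C^d$ the operator $\sum\bar\xi_jX_j$ is a contraction in $\mathcal X$. So \eqref{max} gives $\|f\|_\infty\le B$ with an absolute constant $B\ge1$.

Let $n\in N\cap\AB$ with $\|n\|\le1$. Then $nn^*f\in N^d$ by Lemma \ref{ideal}, while $f\perp N^d$. Hence $D(nn^*f,f)=-|n(o)|^2|f(o)|^2\le0$, and Lemma \ref{cacc}(a) applies. By homogeneity and summation over the coordinates,
\begin{equation}\label{cn}
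\int|n|^2|f'|^2dA\le72B^2\|n\|^2,\qquad n\in(N\cap\AB)^d.
\end{equation}
Now let $g\in\MM$ and $n\in(N\cap\AB)^d$, with $\|g\|\le1$ and $\|n\|\le1$. We have $g^*n\in N^d$, and so $\langle f,g^*n\rangle=0$. We subtract this from $\langle gf,n\rangle$. The terms at $o$ cancel, since $g^*(o)=\overline{g(o)}$, and we are left with
$$\langle gf,n\rangle=\int g'\,(f|n')\,dA+\int\big(g-\overline{g^*}\big)(f'|n')\,dA-\int\overline{(g^*)'}\,(f'|n)\,dA.$$
By \eqref{star} and \eqref{cn}, the three integrals have modulus at most $B$, $2$ and $9B$. As $N\cap\AB$ is dense in $N$, the projection of $gf$ onto $N^d$ has norm at most $12B$. Its projection onto $(N^\perp)^d$ has norm at most $1$, because \eqref{comm} gives
\begin{equation}\label{lift}
Q(g\,X_jQ1)=X_jQg.
\end{equation}
Thus $\|gf\|\le(12B+1)\|g\|$ for $g\in\MM$. By density this inequality and \eqref{lift} hold for all $g\in\DD$. The last assertion of the theorem is proved, and the case $d=1$ gives the first one.
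\end{proof}

Pick's theorem is the case where $N$ is defined by zeros.

\begin{cor}\label{corpick}
Let $E$ be any subset of $R$ and $\lambda:E\to\mathbb C$. If $\lambda$ is the restriction of a multiplier of norm at most $1$, then the kernel $(1-\lambda(z)\overline{\lambda(w)})K(z,w)$ is positive semi-definite on $E$. Conversely, if this kernel is positive semi-definite, then $\lambda$ has extensions in $\DD$, and the one of least norm is a multiplier of norm at most $C$.
\end{cor}

\begin{proof}
Let $N$ be the space of functions in $\DD$ that vanish on $E$, so that $N^\perp$ is the closed span of the $K_w$, $w\in E$. The positivity says exactly that $K_w\mapsto\overline{\lambda(w)}K_w$ defines a contraction $X^*$ of $N^\perp$. If $\lambda=\varphi|_E$ this map is the restriction of $M_\varphi^*$, which proves the first claim. For the converse, $X^*$ commutes with every $M_\varphi^*|_{N^\perp}$, so $X\in\mathcal X$. The function $f=XQ1$ satisfies $f(w)=\langle Q1,X^*K_w\rangle=\lambda(w)$ on $E$. It is the extension of least norm because it lies in $N^\perp$.
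\end{proof}

Applying Theorem \ref{main} to the compression of a multiplier, we also get the following

\begin{cor}
The orthogonal projection onto any invariant subspace of $\DD$ maps $\MM$ into itself, with norm at most $C+1$.
\end{cor}

Three remarks on the scope of these results are in order.
\begin{enumerate}
\item[(i)] With our norm some constant is needed, even in the unweighted disk. Take $o=0$ and $N=z^2\DD$. The compression of $M_z$ has norm $1$, whereas any multiplier $\varphi=z+O(z^2)$ satisfies $\|\varphi\|_\MM\ge\|z\varphi\|\ge\sqrt2$.
\item[(ii)] In the Hardy space the interpolant of least norm does not solve the problem. For $N=z^mH^2$ it is a partial sum of the Taylor series, and these sums are not uniformly bounded on the unit ball of $H^\infty$. Recall also that the exact Pick theorem for $H^\infty$ of a finitely connected domain involves a whole family of kernels \cite{abr}.
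\item[(iii)] Theorem \ref{main} covers scalar and column data. We do not prove it for rows or general matrices, and we do not know whether $\DD(R)$ always has an equivalent norm with the complete Pick property.
\end{enumerate}

\section{Carleson measures and interpolating sequences}
We now extend to $R$ the two other theorems recalled in the introduction. By Theorem \ref{range} we have $\re K\ge1-\log2$ and $|\im K|\le\pi/2$, so that
\begin{equation}\label{reK}
0<|K(z,w)|\le6\re K(z,w),\qquad z,w\in R.
\end{equation}

\subsection{Carleson measures}
The positive kernel $\re K$ defines a capacity in the classical way.

\begin{df}
The energy of a finite positive measure $\sigma$ with compact support in $R$ is
$$\mathcal E(\sigma)=\iint\re K(z,w)\,d\sigma(z)d\sigma(w)=\Big\|\int K_w\,d\sigma(w)\Big\|^2.$$
The capacity $\capa(E)$ of a compact set $E$ is the supremum of $1/\mathcal E(\sigma)$ over the probability measures $\sigma$ on $E$.
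\end{df}

\begin{theo}\label{carl}
For a locally finite positive Borel measure $\mu$ on $R$, the following statements are equivalent, and the best constants satisfy $c_3\le c_2\le c_1\lesssim c_3$.
\begin{itemize}
\item[{\rm(i)}] $\int|f|^2d\mu\le c_1\|f\|^2$ for all $f\in\DD$,
\item[{\rm(ii)}] $\mathcal E(\mu|_E)\le c_2\,\mu(E)$ for all compact $E\subset R$,
\item[{\rm(iii)}] $\mu(E)\le c_3\capa(E)$ for all compact $E\subset R$.
\end{itemize}
\end{theo}

\begin{proof}
The number $\mathcal E(\sigma)^{1/2}$ is the norm of the functional $f\mapsto\int fd\sigma$ on $\DD$. So (i) $\Rightarrow$ (ii) by the Cauchy--Schwarz inequality. For (ii) $\Rightarrow$ (iii), take $\sigma=\mu|_E/\mu(E)$ when $\mu(E)>0$.

For (iii) $\Rightarrow$ (i) we follow Maz'ya's proof of the strong capacitary inequality \cite{maz}, with Lemma \ref{trunc} in place of the usual truncation. If $g\in\DD$ and $\re g\ge1$ on $E$, then $1\le\|g\|^2\mathcal E(\sigma)$ for every probability measure $\sigma$ on $E$, so $\capa(E)\le\|g\|^2$. The choice $g=1$ gives $\mu(R)\le c_3$.

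Let $\|f\|\le1$ and $t\ge2$. Let $\theta_t,s,\tau$ be associated with $f$, and put $g_t=2(1-\theta_t^2)$. On the open set $\{|f|>2t\}$ we have $|\theta_t|^2\le2/5$, hence $\re g_t\ge1$. By inner regularity, $\mu(|f|>2t)\le c_3\|g_t\|^2$. Moreover $|g_t(o)|\le2/t^2$, and \eqref{theta} gives
$$|g_t'|\lesssim\frac{t^2(|f|+2)}{s^4}\,\tau\le\frac{|f|+2}{t^2+|f|^2}\,\tau.$$
Since
$$\int_2^\infty\frac{(|f|+2)^2\,t\,dt}{(t^2+|f|^2)^2}=\frac{(|f|+2)^2}{2(4+|f|^2)}\le1,$$
Fubini's theorem yields $\int_2^\infty t\|g_t\|^2dt\lesssim1$. Therefore
$$\int|f|^2d\mu\le16\mu(R)+8\int_2^\infty t\,\mu(|f|>2t)\,dt\lesssim c_3,$$
as required.
\end{proof}

Together with \eqref{mult}, this describes the multipliers.

\begin{cor}
A holomorphic function $\varphi$ on $R$ is a multiplier if and only if it is bounded and there is a constant $c$ such that $\int_E|\varphi'|^2dA\le c\capa(E)$ for all compact $E\subset R$.
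\end{cor}

\subsection{Interpolating sequences}
Let $(z_j)$ be a sequence in $R$, and let $e_j=K_{z_j}/\|K_{z_j}\|$.

\begin{df}
The sequence $(z_j)$ is separated if there is $\delta>0$ such that $|\langle e_i,e_j\rangle|^2\le1-\delta^2$ whenever $i\ne j$.
\end{df}

\begin{theo}\label{interp}
The following statements are equivalent.
\begin{itemize}
\item[{\rm(i)}] The map $\varphi\mapsto(\varphi(z_j))$ sends $\MM$ onto $\ell^\infty$,
\item[{\rm(ii)}] The map $f\mapsto(f(z_j)/\|K_{z_j}\|)$ sends $\DD$ into and onto $\ell^2$,
\item[{\rm(iii)}] $(z_j)$ is separated and $\sum_j\delta_{z_j}/K(z_j,z_j)$ is a Carleson measure.
\end{itemize}
The constant of interpolation in {\rm(i)} is bounded in terms of $\delta$ and the Carleson constant only.
\end{theo}

The scheme of the proof comes from the theory of complete Pick spaces \cite{AHMR2,hartz}, where the Kadison--Singer theorem or the exact Pick property is used. Thanks to \eqref{reK}, a condition whose relevance was observed by B\o e \cite{boe}, the elementary paving of non-negative matrices from \cite{BHKW} will be enough.

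\begin{proof}
Statement (ii) means that $\|\sum c_je_j\|^2$ is comparable to $\sum|c_j|^2$. If (i) holds, the open mapping theorem shows that all sequences of signs $\varepsilon_j$ are interpolated by multipliers $\varphi$ of uniformly bounded norm. Since $M_\varphi^*e_j=\varepsilon_je_j$, the norms $\|\sum\varepsilon_jc_je_j\|$ are all comparable, and averaging their squares over the signs gives (ii). The implication (ii) $\Rightarrow$ (iii) is immediate.

Assume (iii), and let $c\ge1$ be the Carleson constant. By Montel's theorem and Fatou's lemma, it suffices to prove (i) for finitely many points, with a bound depending only on $c$ and $\delta$.

We first split the points into a bounded number of almost orthogonal families. The Gram matrix $\Gamma=[\langle e_j,e_i\rangle]$ has norm at most $c$, and so has its entrywise real part. Let $A_{ij}=|\Gamma_{ij}|$ for $i\ne j$, and $A_{ii}=0$. By \eqref{reK}, $\|A\|\le6c$. The vector $p=\sum_{m\ge0}(A/12c)^m(1,\dots,1)$ has positive entries, and $Ap\le12c\,p$ entrywise. Let $q=\lceil24c\rceil$. Among the partitions of the indices into $q$ classes, possibly empty, choose one that minimizes the sum of $A_{ij}p_ip_j$ over the pairs $i,j$ in a common class. Moving $i$ to another class does not decrease this sum, so
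$$\sum_{j\text{ in the class of }i}A_{ij}p_j\le\frac{(Ap)_i}q\le\frac{p_i}2.$$
By Schur's test, the Gram matrix of each class has its spectrum in $[1/2,3/2]$.

Fix a class $I$, and let $N$ be the space of functions that vanish at $z_j$ for all $j\in I$. Then
$$\frac12\|g\|^2\le\sum_{j\in I}\frac{|g(z_j)|^2}{K(z_j,z_j)}\le\frac32\|g\|^2,\qquad g\in N^\perp.$$
For $j\in I$ let $X_jg$ be the element of $N^\perp$ that equals $g(z_j)$ at $z_j$ and $0$ at the other points of the class. Then $X_j\in\mathcal X$ and $\sum_j\|X_jg\|^2\le3\|g\|^2$. We apply Theorem \ref{main} to each class and put the resulting columns together. This gives a column $\psi=(\psi_j)$ with
$$\psi_j(z_j)=1\ \text{ for all }j,\qquad\|\psi\|_\MM\le\beta:=C\sqrt{3q}.$$

Next we separate each point from all the others. For $i\ne j$, the values $\delta$ at $z_i$ and $0$ at $z_j$ satisfy \eqref{pick}. So Corollary \ref{corpick} gives $\varphi_{ij}\in\MM$ with $\varphi_{ij}(z_i)=1$, $\varphi_{ij}(z_j)=0$ and $\|\varphi_{ij}\|_\MM\le C/\delta$. Since $|\psi|\le\beta$, the set $J_i=\{j:|\psi_j(z_i)|>1/2\}$, which contains $i$, has at most $4\beta^2$ elements. The product $H_i=\prod_{j\notin J_i}(1-\psi_j^2)$ satisfies
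$$|H_i|\le e^{\beta^2},\qquad|H_i'|\le2\beta e^{\beta^2}|\psi'|,\qquad|H_i(z_i)|\ge e^{-2\beta^2}.$$
By \eqref{mult}, the multiplier norm of
$$h_i=\frac{H_i}{H_i(z_i)}\prod_{j\in J_i\setminus\{i\}}\varphi_{ij}$$
is at most a number $\beta_1$ depending only on $c$ and $\delta$. Moreover $h_i(z_i)=1$, and $h_i(z_j)=0$ for $j\ne i$.

Finally let $|a_i|\le1$. The column $\eta=(a_ih_i\psi_i)$ satisfies $\|\eta\|_\MM\le\beta_1\beta$, because $\|g\eta\|^2\le\beta_1^2\sum_i\|g\psi_i\|^2$. The function $\varphi=\sum_i\eta_i\psi_i$ takes the value $a_i$ at $z_i$, and
$$|\varphi|\le\beta_1\beta^2,\qquad|\varphi'|\le\beta|\eta'|+\beta_1\beta|\psi'|.$$
By \eqref{mult}, $\|\varphi\|_\MM\le5\beta_1\beta^2$. This proves (i).
\end{proof}

\end{document}
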